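\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\Y}{\mathscr Y}
\newcommand{\HH}{\mathscr H}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\tube}[1]{\mathopen]#1\mathclose[}
\DeclareMathOperator{\Sp}{sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\ord}{ord}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{pa}[thm]{}
\newtheorem{rem}[thm]{Remarks}
\numberwithin{equation}{thm}
\newcommand{\step}[2]{\smallskip\emph{Step #1: #2.}}

\title{Homeomorphisms of Berkovich spaces and links of singularities}
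\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be an uncountable algebraically closed field of characteristic zero. We prove that every homeomorphism between normal Berkovich spaces over $k((t))$, without boundary and of dimension at least two, comes from a unique isomorphism of their structure sheaves. It follows that a complete normal local ring of dimension at least three with residue field $k$ is determined by the topological space underlying its non-archimedean link, and that its automorphism group is the homeomorphism group of that space. In particular, the non-archimedean analogue of Mumford's smoothness criterion holds in every dimension at least three.
\end{abstract}

\maketitle

\section{Introduction}

Berkovich geometry attaches to a singularity a compact Hausdorff space which plays the role of its link. If $(R,\mathfrak m)$ is the completed local ring of the singularity, this \emph{non-archimedean link} $T_R$ is the set of semivaluations $v\colon R\to[0,\infty]$ with $\min v(\mathfrak m)=1$, with the topology of pointwise convergence. For $R=\C[[x,y]]$ it is the valuative tree of Favre and Jonsson \cite{FJ}. Fantini \cite{Fan} equipped $T_R$ with a $G$-topology and a sheaf of analytic functions. He showed that it is then locally isomorphic to an analytic space over a field of Laurent series, and that a normal ring $R$ is recovered as the ring of functions bounded by one.

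The topological space alone has so far appeared to be a coarse invariant. By work of Thuillier \cite{Thu}, for an isolated singularity it has the homotopy type of the dual complex of a resolution. For normal surfaces, de Felipe \cite{dF} proved that its homeomorphism type records only the dual graph, up to subdividing edges and attaching trees. A smooth point, a rational singularity and the cone over an elliptic curve therefore have homeomorphic links. The results on surfaces in \cite{Fan}, and the characterization of sandwiched singularities by Fantini, Favre and Ruggiero \cite{FFR}, make essential use of the analytic structure. Hrushovski, Loeser and Poonen \cite{HLP} found a similar flexibility for Berkovich curves.

In this paper we show that in higher dimension the topology determines everything. Let $k$ be an uncountable algebraically closed field of characteristic zero, for instance $\C$. Our main result, Theorem~\ref{main}, states that \emph{every homeomorphism between normal $k((t))$-analytic spaces without boundary, of dimension at least two, is analytic}. Here an analytic isomorphism need not respect $t$ or the field of constants. The statement is local: the spaces need not be compact or algebraic, and nothing is assumed on the map and its inverse besides continuity.

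We deduce in Theorem~\ref{links} that \emph{for complete normal local domains $R$ and $R'$ of dimension at least three with residue field $k$, every homeomorphism $T_R\to T_{R'}$ is induced by a unique ring isomorphism $R'\to R$}. For the classical link, Mumford \cite{Mum} proved that a normal surface point whose link is a sphere is smooth, and Brieskorn \cite{Bri} showed that this fails in higher dimension. The non-archimedean link behaves in the opposite way. It does not detect smoothness of surfaces, while from dimension three on it detects smoothness and every other invariant of the ring.

The closest results we know of concern the Zariski topology. Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS} reconstruct normal projective varieties from it, and Castle and O'Gorman \cite{CO} extend this to quasi-projective varieties over uncountable algebraically closed fields. We use the theorem of \cite{CO} once, to identify open parts of special fibers. Three classical ideas also enter the proof: the fundamental theorem of affine geometry, the algebraic Hartogs theorems of Palais \cite{Pal}, and Rudin's observation \cite{Rud} that a maximum principle can force analyticity. We prove the versions that we need.

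The paper is organized as follows. Section~\ref{s:prelim} contains preliminaries on formal models, a maximum principle and a converse to it. In Section~\ref{s:G} we show that a homeomorphism respects the $G$-topology. In Section~\ref{s:graphs} we show that near a divisorial point it preserves hypersurfaces with smooth reduction, together with their orders of contact. From this we deduce in Section~\ref{s:div} that it is analytic there. Section~\ref{s:cont} extends analyticity to the whole space, and Section~\ref{s:links} gives the application to singularities.

\section{Models and the maximum principle}\label{s:prelim}

In this section we fix our terminology and prove two general lemmas. We refer to \cite{Ber}, \cite{BGR} and \cite{BL} for the foundations.

\begin{pa}
Throughout, $k$ and $k'$ are uncountable algebraically closed fields of characteristic zero. A \emph{space} over $k((t))$ is a reduced Hausdorff $k((t))$-analytic space without boundary and of pure dimension. \emph{Affinoid} means strictly affinoid, and a \emph{domain} is a finite union of affinoid domains. Every point of a space has a basis of affinoid neighborhoods. We write $\Int$ for the topological interior, and call a subset \emph{small} if it lies in the interior of an affinoid domain. The residue field of $\HH(x)$ is denoted by $\kappa(x)$, and $d(x)$ is its transcendence degree over $k$.

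As in \cite{Fan}, our morphisms need not preserve $t$. We do not ask them to be $k$-linear either. Let $W$ and $W'$ be reduced affinoid spaces over $k((t))$ and $k'((t'))$. A ring homomorphism $\OO(W')\to\OO(W)$ which preserves power-bounded elements and sends $t'$ to a topologically nilpotent element is continuous. After rescaling seminorms it induces a continuous map $W\to W'$, along which domains and their analytic functions pull back. A \emph{morphism} is a map which is $G$-locally of this form, together with the pullback of functions. An \emph{analytic isomorphism} is an invertible morphism.
\end{pa}

\begin{pa}\label{models}
Let $W$ be an affinoid domain of a space of dimension $n$. A \emph{model} $\Y$ of $W$ is obtained by blowing up an open ideal $\fa$ of $\OO^\circ(W)$ and taking the integral closure in the generic fiber. Its reduced special fiber $\Y_0$ is projective over the canonical reduction of $W$, and $\fa\OO_\Y$ is ample on it. The image of $x$ under the surjection $\Sp\colon W\to\Y_0$ is the \emph{center} of $x$. By the dimension of a point of $\Y_0$ we mean that of its closure. The \emph{tube} of $S\subset\Y_0$ is $\tube S=\Sp^{-1}(S)$, and the tube of a closed point is a \emph{formal fiber}. We use the following standard facts.
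\begin{enumerate}
\item Tubes of closed sets are open in $W$, and tubes of open sets are domains. Every domain in $W$ is the tube of an open set on all sufficiently fine models.
\item The tube of an affine open set $O$ is affinoid, with canonical reduction $O$. Each generic point of $O$ has a single preimage, and these preimages form the Shilov boundary \cite[2.4.4]{Ber}.
\item The set $\Int W$ consists of the points whose center on the canonical reduction of $W$ is closed \cite[\S2.5]{Ber}.
\item If $W$ is normal, the formal fibers are connected \cite[7.3.6]{dJ}.
\end{enumerate}
The number $d(x)$ is the largest dimension of the center of $x$ on a model. The points with $d(x)=n$ are called \emph{divisorial}. They lie over generic points of special fibers, and they are dense.

A \emph{chart} at a divisorial point $\eta$ is a small affinoid domain $V$ with Shilov boundary $\{\eta\}$ such that $\OO^\circ(V)\cong B[[s]]$, where the canonical reduction $E=\Spec B$ is smooth and irreducible. Charts exist by generic smoothness. To \emph{shrink} a chart is to replace it by the tube of a nonempty affine open subset of $E$. Any domain containing $\eta$ contains a shrinking of $V$, and two charts at $\eta$ have a common shrinking.
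\end{pa}

\begin{lem}\label{closure}
Let $\Y$ be a model of $W$ and let $x\in W$.
\begin{enumerate}
\item If $O\subset\Y_0$ is open and $\tube O$ is a neighborhood of $x$ in $W$, then $\overline{\Sp(x)}\subset O$.
\item A closed point $c$ lies in $\overline{\Sp(x)}$ if and only if $x$ lies in the closure of $\tube c$.
\end{enumerate}
\end{lem}

\begin{proof}
By properness, the closure of the center of $x$ on a finer model maps onto $\overline{\Sp(x)}$. For (i), choose a domain $Q$ with $x\notin Q$ and $Q\cup\tube O=W$. On a finer model $Q$ is the tube of an open set. The closure of the center of $x$ avoids that open set, so it lies over $O$.

If $c\in\overline{\Sp(x)}$, then (i), applied on finer models, shows that every affinoid neighborhood of $x$ meets $\tube c$. Otherwise the tube of $\overline{\Sp(x)}$ is a neighborhood of $x$ disjoint from $\tube c$.
\end{proof}

\begin{pa}\label{inner}
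Let $Q$ be a domain in a space of dimension $n$. A divisorial point $\eta\in Q$ is \emph{inner} for $Q$ if every chart at $\eta$ contains a point of $\Int Q$ whose center on $E$ is not closed. It is enough to test this on the shrinkings of one chart.

We will use the following criterion. Suppose that, for some chart, there is a morphism from $E$ to a variety of dimension less than $n$ such that every point of the chart whose center maps to a closed point lies in $\Int Q$. Then $\eta$ is inner, because the fibers of the morphism have positive dimension. In particular, if $Q$ is affinoid, every divisorial point outside its Shilov boundary is inner.
\end{pa}

\begin{lem}\label{max}
Let $Q$ be a nonempty small domain and let $e\in\OO(Q)$. Then $|e|$ attains its maximum at a divisorial point which is not inner for $Q$.
\end{lem}

\begin{proof}
We may assume that $e\ne0$ and, replacing $e$ by some $e^at^b$, that the maximum is $1$. Write $Q\subset\Int W$ and $Q=\tube O$ on a model $\Y$ of $W$. Then $e$ has a reduction $\tilde e$, which is a regular function on $O$. Let $M$ be the set of components of $O$ on which $\tilde e$ is not zero. Among the corresponding divisorial points choose one, $\eta$, where $|\fa|$ is largest. A suitable ample invertible sheaf $\mathcal L=t^{-j}\fa^i\OO_\Y$ then has absolute value at most $1$ at all these points, and exactly $1$ at $\eta$.

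Suppose that $\eta$ is inner. By \ref{models}(iii) and Lemma~\ref{closure}(i), the closure of the center of a point of $\Int Q$ is complete and contained in $O$. Hence there is a complete irreducible curve $\Gamma\subset O$ meeting the open set where $\tilde e\neq0$ and $\mathcal L=\OO_\Y$. The function $\tilde e$ is a nonzero constant on $\Gamma$, so every component meeting $\Gamma$ belongs to $M$. Therefore $\mathcal L\subset\OO_\Y$ near $\Gamma$. The resulting map $\mathcal L|_\Gamma\to\OO_\Gamma$ is nonzero, which contradicts ampleness.
\end{proof}

The next lemma is our converse to the maximum principle. Let $\T=k((t))\{y_1,\dots,y_m\}$ be the Tate algebra and let $H$ be the completion of its fraction field for the Gauss norm.

\begin{lem}\label{finite}
Let $L=\prod L_i$ be a finite product of finite extensions of $H$, with the maximum norm, and let $\B\subset L$ be a $\T$-subalgebra. Assume that for every $b\in\B$ with $\|b\|\le1$ the residues $\tilde b_i\in\widetilde{L_i}$ are integral over $k[y]$. Then $\B$ is closed in $L$, and its unit ball $\B^\circ$ is a finite $\T^\circ$-module of rank at most $\dim_HL$.
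\end{lem}

\begin{proof}
The hypothesis passes to the closure of $\B$, and submodules of a finite Banach $\T$-module are closed. So we may assume that $\B$ is closed. The ring $S=\operatorname{gr}(L)/(t-1)$ is a finite \'etale $k(y)$-algebra of dimension $\dim_HL$. For nonzero $b\in\B$, some $b^it^j$ with $i>0$ has norm one. Hence the image in $S$ of the leading form of $b$ is integral over $k[y]$.

The norm induces a finite filtration on $\B^\circ/t\B^\circ$, whose associated graded module thus embeds in the integral closure of $k[y]$ in $S$. So $\B^\circ/t\B^\circ$ is finite over $k[y]$, of rank at most $\dim_HL$. Since $\B^\circ$ is $t$-adically complete and has no $t$-torsion, it is finite over $\T^\circ$, of the same rank.
\end{proof}

\begin{cor}\label{nopoles}
Let $V$ be a normal affinoid space of pure dimension, with Shilov boundary $\{\eta_i\}$. Let $\B\subset\prod\HH(\eta_i)$ be a subalgebra containing $\OO(V)$. Assume that for every $b\in\B$ with $\|b\|\le1$, each $\tilde b_i$ is regular on the normalization of the corresponding component of the canonical reduction of $V$. Then $\B=\OO(V)$.
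\end{cor}

\begin{proof}
Choose a Noether normalization $\T\subset\OO(V)$. Then $\OO(V)\otimes_\T H=\prod\HH(\eta_i)$. By Lemma~\ref{finite}, $\B$ is finite and torsion-free over $\T$, of the same rank as $\OO(V)$. We conclude by normality.
\end{proof}

\section{Recovering the $G$-topology}\label{s:G}

From now on $X$ and $X'$ are normal spaces of dimension at least two over $k((t))$ and $k'((t'))$, and $h\colon X\to X'$ is a homeomorphism. We set $n=\dim X$. Everything we prove for $h$ also holds for $h^{-1}$. In this section we show that $h$ preserves domains and induces isomorphisms between the reductions of suitable charts.

\begin{lem}\label{disjoint}
Let $(Q_i)_{i\in I}$ be an uncountable family of pairwise disjoint domains in an affinoid domain $W$. Then $W$ has a model each of whose formal fibers is disjoint from $Q_i$ for infinitely many $i$.
\end{lem}

\begin{proof}
Each $Q_i$ is a finite union of rational domains. So it is defined by a positive Boolean combination of inequalities
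\[
\max(|f|,|t^N|)\le\max(|g|,|t^N|),\qquad f,g\in\OO^\circ(W).
\]
Only the classes of $f$ and $g$ modulo $t^N$ matter, and $\OO^\circ(W)/t^N$ has countable dimension over $k$. After passing to an infinite subset of $I$, we may assume that $N$ and the shape of the formula are independent of $i$. We may also assume that the functions $f_{i1},\dots,f_{im}$ occurring in it lie in a fixed finite-dimensional $k$-vector space.

Fix a nonprincipal ultrafilter on $I$, to which ``almost all'' will refer. Let $L_j$ be the smallest vector space containing $f_{ij}$ for almost all $i$. Take a model on which the ideals $\fa_j=(L_j,t^N)$ are invertible, and a closed point $c$ of it. Either $t^N$ generates $\fa_j$ at $c$, or the elements of $L_j$ which do not generate it form a proper subspace. In both cases $\max(|f_{ij}|,|t^N|)=|\fa_j|$ on $\tube c$ for almost all $i$. Thus $Q_i\cap\tube c$ is the same set for almost all $i$. By disjointness it is empty.
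\end{proof}

In the next two statements $W\subset X$ and $W'\subset X'$ are affinoid domains, $\Y'$ is a model of $W'$, and $N$ is a domain contained in $\Omega=\Int W\cap h^{-1}(\Int W')$.

\begin{lem}\label{closedcenter}
For every sufficiently fine model $\Y$ of $W$, if $x\in N$ has closed center on $\Y$ then $h(x)$ has closed center on $\Y'$.
\end{lem}

\begin{proof}
The standard affine cover of the blowup gives a finite cover of $W'$ by rational domains $V'$. For each of them there is a function $g$, invertible on $V'$, such that $\OO(W')[1/g]$ is dense in $\OO(V')$. Choose finitely many $e\in\OO(W')[1/g]$ whose reductions generate the coordinate ring of the canonical reduction of $V'$. A point $x'\in V'$ with non-closed center gives a transcendental residue to one of these $e$. It suffices to treat one pair $(V',e)$.

Suppose that $e$ has transcendental residue at $x'$, and let $U$ be an affinoid neighborhood of $x'$ in $V'$. For all but finitely many $a\in k'$, the function $\tilde e-a$ on the canonical reduction of $U$ is not a unit and vanishes on no component. Then $e-a$ has a zero in $U$, since otherwise its inverse would have norm one. So every neighborhood of $x'$ meets $V'\cap\{e=a\}$ for all but finitely many $a$.

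Let $N_1\subset\Omega$ be a compact neighborhood of $N$. For $a\in k'$ choose a domain $Q_a$ with
\[
N_1\cap h^{-1}\big(V'\cap\{e=a\}\big)\subset Q_a\subset\Omega\cap h^{-1}\{g\ne0,\ |e-a|<1\}.
\]
This is possible because the left side is compact and the right side is open. The $Q_a$ are pairwise disjoint. On any model dominating that of Lemma~\ref{disjoint}, a point $x\in N$ with closed center has a neighborhood in $N_1$ which avoids $Q_a$ for infinitely many $a$. So $h(x)$ is not a point $x'$ as above.
\end{proof}

\begin{prop}\label{Gcont}
For every sufficiently fine model $\Y$ of $W$ we have $N=\tube O$ with $O$ open, and there is a continuous map $\varphi\colon O\to\Y'_0$ such that $\varphi\circ\Sp=\Sp\circ h$ on $N$. Moreover $\dim\varphi(\xi)\le\dim\xi$ for all $\xi\in O$.
\end{prop}

\begin{proof}
Choose domains $N_1,N_2\subset\Omega$ with $N\subset\Int N_1$ and $N_1\subset\Int N_2$. Take $\Y$ as in Lemma~\ref{closedcenter} for $N_2$, such that all three domains are tubes of open sets. If $c$ is a closed point with $\tube c\subset N_2$, then the connected set $h(\tube c)$ lies in a single formal fiber, say that of $\varphi(c)$. For $x\in N_1$, Lemma~\ref{closure}(i) shows that $\varphi$ is defined on the closed points of $\overline{\Sp(x)}$. We claim that, on closed points,
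\begin{equation}\label{onto}
\varphi\big(\overline{\Sp(x)}\big)=\overline{\Sp(h(x))}\qquad(x\in N_1).
\end{equation}
The inclusion $\subset$ follows from Lemma~\ref{closure}(ii). Applying the same construction to $h^{-1}$, on a domain containing $h(N_1)$, gives a model $\Y''$ dominating $\Y'$ and a map $\psi$ from closed points of $\Y''_0$ to closed points of $\Y_0$. A point $c'$ of the right side of \eqref{onto} lifts to a point $c''$ in the closure of the center of $h(x)$ on $\Y''$. Then $\psi(c'')\in\overline{\Sp(x)}$ and $\varphi(\psi(c''))=c'$. This proves \eqref{onto}, and by symmetry also its analogue for $\psi$.

By \eqref{onto}, the center of $h(x)$ depends only on that of $x$. This defines $\varphi$ on $O$. To prove continuity, let $C\subset\Y_0'$ be closed. Choose a domain $N'$ with $h(N)\subset N'\subset h(N_1)$, and take $\Y''$ so fine that $N'$ is the tube of an open set. The centers on $\Y''$ of the points of $N'\cap\tube C$ form a locally closed set. Its generic points are the centers of finitely many points $h(x_i)$ with $x_i\in N_1$. Equation \eqref{onto} for $\psi$ and for $\varphi$ gives $\varphi^{-1}(C)=O\cap\bigcup_i\overline{\Sp(x_i)}$, which is closed.

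For the last assertion we may enlarge $N$ and assume that $\overline\xi\subset O$. Then $\varphi\colon\overline\xi\to\overline{\varphi(\xi)}$ is continuous and, on closed points, maps irreducible closed sets onto irreducible closed sets. So descending chains of irreducible closed subsets of the target lift to the source.
\end{proof}

\begin{pa}\label{pairs}
It follows that $h$ and $h^{-1}$ send domains to domains and that $d(h(x))=d(x)$. In particular $\dim X'=n$, and $h$ preserves divisorial points.

Consider pairs $(x,\nu)$, where $\nu$ is a valuation of $\kappa(x)$ trivial on $k$. A pair \emph{lies in} a domain $Q$ if $x\in Q$ and $\nu$ has a center on the special fiber of a formal model of $Q$. This always holds when $x\in\Int Q$. The pairs are the points of the associated adic space, and they correspond bijectively to the prime filters of domains \cite{vdPS}. So $h$ lifts to a bijection on pairs which respects membership in domains.

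Let $Z$ be a closed analytic subspace of an affinoid domain $W\subset X$. For $x\in Z$, whether $(x,\nu)$ lies in a domain $Q\subset W$ depends only on $Q\cap Z$. We obtain the following principle: \emph{two domains in $h(W)$ with the same trace on $h(Z)$ contain the same pairs $(x',\nu')$ with $x'\in h(Z)$.} In particular, suppose that $e$ is a function on a domain $Q'\subset h(W)$ with $|e|\le1$ on $Q'\cap h(Z)$. Then $\nu'(\tilde e)\ge0$ for every such pair lying in $Q'$.
\end{pa}

We now use the following case of \cite[main theorem, irreducible case]{CO}: \emph{every Zariski homeomorphism between irreducible normal quasi-projective varieties of dimension at least two, over uncountable algebraically closed fields of characteristic zero, is induced by an isomorphism of schemes lying over an isomorphism of the ground fields.}

\begin{prop}\label{charts}
For every divisorial point $\eta\in X$ there are charts $V$ at $\eta$ and $V'$ at $h(\eta)$ with $h(V)=V'$, such that $h$ induces an isomorphism of schemes $E\to E'$ between their reductions.
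\end{prop}

\begin{proof}
Start with a chart $V'$ at $h(\eta)$. Proposition~\ref{Gcont} gives a chart $V\subset h^{-1}(V')$ at $\eta$ with an induced continuous map $\varphi\colon E\to E'$. It then gives a chart $V''\subset h(V)$ at $h(\eta)$ with an induced continuous map $\psi\colon E''\to E$. We may assume that $V''$ is a shrinking of $V'$, so that $E''$ is open in $E'$. Then $h^{-1}(V'')$ is the tube of $\varphi^{-1}(E'')$, and $\varphi$ and $\psi$ are inverse homeomorphisms between $\varphi^{-1}(E'')$ and $E''$. The theorem just quoted applies. It shows in particular that $\varphi^{-1}(E'')$ is affine.
\end{proof}

\begin{cor}\label{transfer}
A divisorial point $\eta$ is inner for a domain $Q$ if and only if $h(\eta)$ is inner for $h(Q)$. In particular, if $Q$ is affinoid and $h(Q)$ is small, then the absolute value of a function on $h(Q)$ attains its maximum at the image of a Shilov point of $Q$.
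\end{cor}

\begin{proof}
Combine Proposition~\ref{charts} with \ref{inner} and Lemma~\ref{max}.
\end{proof}

\section{Graphs}\label{s:graphs}

In this section and the next we work in the charts of Proposition~\ref{charts}. The main result of this section, Proposition~\ref{graphs}, says that $h$ preserves hypersurfaces with smooth reduction.

\begin{pa}
Using the isomorphism $E\cong E'$, identify both $\OO^\circ(V)$ and $\OO^\circ(V')$ with $A=B[[s]]$. Then $h$ becomes a homeomorphism of $V$ over $E$, and it preserves every shrinking of $V$. We regard $V$ as an affinoid space over $k((s))$ and call its $k((s))$-rational points \emph{sections}.

A \emph{graph} is a hypersurface $Z=\{F=0\}$ in a shrinking of $V$, where $F$ is power-bounded and $F\bmod s$ is an equation of a smooth irreducible divisor $D$. We keep the notation $V,A,E$ after shrinking. The affinoid space $Z$ has a single Shilov point $\zeta_Z$.

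For $r\in\Q_{>0}$ the \emph{cylinder} $C(F,r)=\{|F|\le|s|^r\}$ is the product of $Z$ with a disc. It has a single Shilov point $\zeta_r$, which tends to $\zeta_Z$ as $r\to\infty$. Corollary~\ref{transfer} therefore gives
\begin{equation}\label{maxZ}
\max_{h(Z)}|g|=|g(h(\zeta_Z))|\qquad(g\in A[1/s]).
\end{equation}
\end{pa}

\begin{lem}\label{cylinder}
Let $Z=\{F=0\}$ be a graph. Let $Q=\{|G|\le1\}$, with $G\in A[1/s]$, be a domain containing $h(Z)$. Assume that $Q$ has a single Shilov point $x'$, centered at the generic point of $D$. Then $Q=h(C(F,r))$ for some $r\in\Q_{>0}$.
\end{lem}

\begin{proof}
The point $x=h^{-1}(x')$ is divisorial, so $|F(x)|=|s|^r$ with $r=a/b$ rational. By Corollary~\ref{transfer} we have $|g|\le|g(x)|$ on $h^{-1}(Q)$ for all $g\in A[1/s]$. In particular $h^{-1}(Q)\subset C(F,r)$.

The residue of $F^b/s^a$ at $x$ is transcendental over $k(D)$. Otherwise it would be a root of a polynomial $P$ over $\OO(D)$ with nonzero constant term. After lifting the coefficients, $g=P(F^b/s^a)$ would satisfy $|g(x)|<1=|g(\zeta_Z)|$, although $\zeta_Z\in h^{-1}(Q)$. Hence $x=\zeta_r$. Applying Corollary~\ref{transfer} to $G$ now gives $h(C(F,r))\subset Q$.
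\end{proof}

\begin{lem}\label{alternative}
Let $Z=\{F=0\}$ be a graph. There is $F'\in A$ with $F'\equiv F\bmod s$ such that one of the following holds:
\begin{enumerate}
\item $F'$ vanishes on $h(Z)$;
\item there are coprime integers $a\geq1$, $b\ge2$ and an element $u\in A$, nonzero on $D$, such that $|F'^b-us^a|<|s|^a$ on $h(Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
The point $\zeta'=h(\zeta_Z)$ is centered at the generic point of $D$. Since $d(\zeta')=n-1$, the field $\kappa(\zeta')$ is algebraic over $k(D)$. Start with $F'=F$. If $F'(\zeta')=0$, then (i) holds by \eqref{maxZ}. Otherwise write $|F'(\zeta')|=|s|^\rho$.

Suppose that $\rho$ is irrational. Then $\zeta'$ is the limit of the Shilov points of $C(F',r)$ as $r$ increases to $\rho$. By Corollary~\ref{transfer}, $F$ vanishes on $h^{-1}(C(F',r))$ for $r>\rho$. This is impossible, since that set contains a divisorial point.

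So $\rho=a/b$ in lowest terms. Put $w=F'^b/s^a$. By \eqref{maxZ} and \ref{pairs}, the residue of $w$ at $\zeta'$ is integral over $\OO(D)$. Let $P$ be its minimal polynomial, whose coefficients lie in $\OO(D)$, and lift them to $A$. Then $|P(w)|<1$ on $h(Z)$ by \eqref{maxZ}. For $c\in D(k)$ the set $h(Z)\cap\tube c=h(Z\cap\tube c)$ is connected. So the residue of $w$ on it is a single root of the specialized polynomial $P_c$.

Suppose that $P_c$ has another root $\lambda$. Then $h(Z)$ is contained in the domain
\[
\{|w|\le1\}\setminus\big(\tube c\cap\{|w-\lambda|<1\}\big).
\]
Take a valuation $\nu'$ of $\kappa(\zeta')$ centered at the point $(c,\lambda)$ of $\Spec\OO(D)[\tilde w]$. The pair $(\zeta',\nu')$ lies in $V$ but not in this domain, contradicting \ref{pairs}. As the characteristic is zero, $P$ has degree one. Thus $|w-u|<1$ on $h(Z)$ for some $u\in A$.

If $b\ge2$ we have (ii). If $b=1$ we replace $F'$ by $F'-us^a$, which increases $\rho$, and repeat. If this never stops, the functions $F'$ converge and their limit satisfies (i).
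\end{proof}

In case (ii) we fix the data $F',a,b,u$ and say that $Z$ is \emph{ramified with exponent $a/b$}. A closed point $c\in D$ is then \emph{ordinary} if $u(c)\ne0$.

\begin{prop}\label{graphs}
The image of a graph $\{F=0\}$ is a graph $\{F'=0\}$ with $F'\equiv F\bmod s$. The map $h$ permutes the sections, and for every section $\alpha$ we have
\begin{equation}\label{orders}
\ord_sF'(h(\alpha))=\ord_sF(\alpha).
\end{equation}
\end{prop}

\begin{proof}
The first two steps show that no graph is ramified.

\step1{Two ramified graphs with the same exponent cannot have reductions meeting transversally at a point which is ordinary for both}
Suppose that $Z_1,Z_2$ do so at $c$, and shrink $V$ so that $u_1,u_2$ are units. For small rational $\varepsilon>0$, the set $h(Z_i)$ is contained in
\[
Q_i=\{|F_i'^b-u_is^a|\le|s|^{a+\varepsilon}\}.
\]
Adjoining $(u_is^a)^{1/b}$ gives a Galois cover of $V$ with the same reduction $E$. The preimage of $Q_i$ in it consists of $b$ disjoint cylinders, which are permuted transitively. Hence $Q_i$ has a single Shilov point, and Lemma~\ref{cylinder} gives $Q_i=h(C(F_i,r_i))$.

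The set $C(F_1,r_1)\cap C(F_2,r_2)\cap\tube c$ is a product of discs, hence connected. On its image $Q_1\cap Q_2\cap\tube c$, the residue of $F_1'/F_2'$ is a $b$-th root of $u_1(c)/u_2(c)$. All $b$ roots occur by Hensel's lemma, since $F_1',F_2'$ are part of a coordinate system on $\tube c$. So the image is disconnected, a contradiction.

\step2{No graph is ramified}
Suppose that $Z$ is ramified. Shrink $V$ so that there are \'etale coordinates $x_1=F,x_2,\dots,x_n\in A$. Since $n\ge2$, Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou} shows that for a general linear form $\ell$ in the $x_i$, the divisor $D_{\ell,\lambda}=\{\ell=\lambda\}$ of $E$ is irreducible for all but finitely many $\lambda\in k$. Choose an uncountable set $\Lambda$ of such forms so that any $n$ elements of $\Lambda\sqcup\{x_1\}$ are linearly independent. Call $\ell\in\Lambda$ \emph{bad} if the graph $\{\ell=\lambda\}$ is ramified for uncountably many $\lambda$.

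Suppose that uncountably many forms are bad. Then two of them, $\ell_1$ and $\ell_2$, each have uncountably many ramified level sets with one common exponent. Choose distinct such values $\lambda_1,\lambda_2,\dots$ for $\ell_1$. For each $m$, only finitely many level sets of $\ell_2$ contain a component of the non-ordinary locus of $D_{\ell_1,\lambda_m}$. So we can choose such a value $\mu$ for $\ell_2$ which avoids these exceptions for all $m$. For all but finitely many $m$, the intersection $D_{\ell_1,\lambda_m}\cap D_{\ell_2,\mu}$ is nonempty and has no component in the non-ordinary locus of $D_{\ell_2,\mu}$. Its general point contradicts Step~1.

So there are $n$ forms $\ell_1,\dots,\ell_n\in\Lambda$ which are not bad. They are nonconstant on $D$. As $k$ is uncountable, there is an ordinary point $c\in D$ such that all the hypersurfaces $\{\ell_i=\ell_i(c)\}$ are graphs satisfying Lemma~\ref{alternative}(i). They meet in $\tube c$ at a section $\alpha$, which lies on $Z$. The point $h(\alpha)$ lies on $n$ graphs with transversal reductions, so it is a section. But $|F'(h(\alpha))|=|s|^{a/b}$ and $b\geq2$, a contradiction.

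\step3{Orders of contact}
Applying Step~2 to $h$ and $h^{-1}$ gives $h(\{F=0\})=\{F'=0\}$. A section is the intersection of $n$ transversal graphs in its formal fiber, so sections are permuted. By Lemma~\ref{cylinder} for $h$ and $h^{-1}$, there is an increasing bijection $r\mapsto r'$ of $\Q_{>0}$ with $h(C(F,r))=C(F',r')$. The positive integers are exactly the numbers $\max\{r:\alpha\in C(F,r)\}$, where $\alpha$ is a section centered on $D$ and not lying on $Z$. The bijection therefore permutes them, so it fixes each of them. This gives \eqref{orders}.
\end{proof}

\begin{pa}\label{congruence}
We record two consequences of \eqref{orders}. First, two sections are congruent modulo $s^N$ if and only if their images are. Indeed, congruence means that the equation of every graph through one of them has order at least $N$ at the other.

Second, if $F_1\equiv F\bmod s^N$ with $N\ge1$, then the equation $F_1'$ can be chosen congruent to $F'$ modulo $s^N$. Indeed, $F_1'$ has order at least $N$ at every section of $\{F'=0\}$. So $F_1'\equiv gF'\bmod s^N$ for some $g\in A$. Necessarily $g\equiv1\bmod s$, and we divide by $g$.
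\end{pa}

\section{Analyticity at divisorial points}\label{s:div}

We keep the notation of Section~\ref{s:graphs} and set $\mathfrak o=k[[s]]$. Near a section, graphs look like affine hyperplanes. We use this to attach to $h$ an automorphism of $\mathfrak o$ at each section, and then assemble these into an automorphism of $A$.

\begin{pa}
Fix a section $\alpha$. Choose \'etale coordinates $x_1,\dots,x_n$ vanishing at $\alpha$, and let $x_i'$ be the equation of the image of $\{x_i=0\}$. The $x_i'$ are coordinates vanishing at $h(\alpha)$. By \ref{congruence}, for each $N\geq1$ there is a bijection $h_N$ of $(\mathfrak o/s^N)^n$, preserving orders of differences, such that
\[
x(\beta)=s^Nz\quad\Longrightarrow\quad x'(h(\beta))\equiv s^Nh_N(z)\bmod s^{2N}.
\]
\end{pa}

\begin{lem}\label{semilinear}
There is a ring automorphism $\sigma_{\alpha,N}$ of $\mathfrak o/s^N$ such that $h_N(az)=\sigma_{\alpha,N}(a)h_N(z)$ for all $a$ and $z$. There is an automorphism $\sigma_\alpha$ of $\mathfrak o$ which is congruent to $\sigma_{\alpha,N}$ modulo $s^{N-1}$ for all $N$.
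\end{lem}

\begin{proof}
Let $\ell$ be a linear form over $\mathfrak o$ which is nonzero modulo $s$. By \ref{congruence}, the images of the graphs $\{\ell(x)=s^Nb\}$, for $b\in\mathfrak o$, have equations which are congruent to each other modulo $s^N$. Let $\ell'$ be their common linear part at $h(\alpha)$ modulo $s^N$. Then $\ell'\equiv\ell\bmod s$. By \eqref{orders} and Taylor expansion, $\ell'(h_N(z))$ depends only on $\ell(z)$.

Taking $\ell=z_i$, we find that $h_N(z)=(u_i\sigma_i(z_i))_i$, where the $u_i$ are units and the $\sigma_i$ are bijections fixing $0$ and $1$. Next take $\ell=z_1-az_j$ with $j\ne1$, and let the other coordinates be zero. Since $\ell'\circ h_N$ vanishes on the kernel of $\ell$, there is $a'$ with $\sigma_1(az)=a'\sigma_j(z)$ for all $z\in\mathfrak o/s^N$. Setting $z=1$ gives $a'=\sigma_1(a)$, and setting $a=1$ gives $\sigma_j=\sigma_1$. So all $\sigma_i$ equal one multiplicative map $\sigma$.

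For $a=1$, the function $\ell'\circ h_N$ on the same plane is a unit multiple of $\sigma(z_1)-\sigma(z_j)$. This difference therefore depends only on $z_1-z_j$, and $\sigma$ is additive.

Finally, $h_N(sz)\equiv s\,h_{N+1}(z)\bmod s^N$. Hence $\sigma_{\alpha,N}\equiv\sigma_{\alpha,N+1}\bmod s^{N-1}$.
\end{proof}

A change of coordinates acts linearly on the source and target of $h_N$, so $\sigma_\alpha$ does not depend on the coordinates. The next lemma is a variant of the results of \cite{Pal}.

\begin{lem}\label{hartogs}
Let $\phi\colon E(k)\to k$ be a function whose restriction to every smooth locally closed divisor is regular. Then $\phi\in B$.
\end{lem}

\begin{proof}
Since $n\ge2$, the function $\phi$ is regular on every smooth locally closed curve. Choose a nonconstant $x\in B$. For all but finitely many $a\in k$ the fiber $E_a$ of $x$ is smooth, and $\phi|_{E_a}$ extends to an element of $B$. As $k$ is uncountable, infinitely many of these extensions lie in one finite-dimensional subspace of $B$. Choose $b_1,\dots,b_m$ in it forming a basis of its $k(x)$-span. Then $\phi=\sum\lambda_i(a)b_i$ on $E_a$, with $\lambda_i(a)\in k$, for infinitely many $a$.

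The generic fiber of $x$ is geometrically reduced. So there are a curve $C$ dominating $\mathbb A^1$ and maps $p_1,\dots,p_m\colon C\to E$ over $\mathbb A^1$ with $\det(b_i\circ p_j)\ne0$. Each $\phi\circ p_j$ is regular on a dense open subset of $C$. By Cramer's rule the $\lambda_i(a)$ are values of rational functions on $C$, and by taking traces we may take these in $k(x)$. We obtain $\rho\in B\otimes_{k[x]}k(x)$ which agrees with $\phi$ on infinitely many fibers.

On any smooth irreducible curve where $x$ is nonconstant, $\rho$ then restricts to the regular function $\phi$. If $\rho$ had a polar divisor, it would have a pole on such a curve through a general point of that divisor. So $\rho\in B$, and $\phi=\rho$.
\end{proof}

\begin{prop}\label{theta}
There is a ring automorphism $\theta$ of $A$ with $\theta(sA)=sA$, compatible with shrinking, such that $h(\{F=0\})=\{\theta(F)=0\}$ for every graph $\{F=0\}$.
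\end{prop}

\begin{proof}
For $f\in A$ define an $\mathfrak o$-valued function $\theta(f)$ on sections by
\[
\theta(f)(h(\alpha))=\sigma_\alpha(f(\alpha)).
\]
We first show that it is analytic along graphs. Let $Z=\{F=0\}$ be a graph and let $N\ge2$. By \ref{congruence}, the image of $\{F=s^Nf\}$ has an equation $F'-s^N\psi_f$ with $\psi_f\in A$. By \eqref{orders}, $\psi_1$ is a unit of $A/F'$.

Let $\alpha\in Z$ be a section, and let $dF$ and $dF'$ be the linear parts at $\alpha$ and $h(\alpha)$. Choose $z\in\mathfrak o^n$ with $dF(z)=1$. The function $F-s^Nf$ has order at least $2N$ at the section with coordinates $s^Nf(\alpha)z$. So \eqref{orders} and Lemma~\ref{semilinear} give
\[
\psi_f(h(\alpha))\equiv dF'\big(h_N(f(\alpha)z)\big)=\sigma_{\alpha,N}(f(\alpha))\,dF'(h_N(z))\mod s^N.
\]
Comparing with the case $f=1$, we obtain $\theta(f)\equiv\psi_f/\psi_1\bmod s^{N-1}$ at all sections of $h(Z)$.

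Now suppose that $g\in A$ is congruent to $\theta(f)$ modulo $s^j$ at all sections, as holds for $j=0$. Let $\phi$ be the reduction modulo $s$ of $(\theta(f)-g)/s^j$. By what precedes, on the sections of any graph $\phi$ is a regular function of the center. Two sections with the same center lie on a common graph, because $n\ge2$. So $\phi$ is a function on $E(k)$, and it belongs to $B$ by Lemma~\ref{hartogs}. We can thus improve the congruence by one order. By completeness $\theta(f)\in A$.

Elements of $A$ are determined by their values at sections, so $\theta$ is a ring homomorphism. The same construction for $h^{-1}$ gives its inverse. The remaining assertions follow from the equality $\ord_s\theta(f)(h(\alpha))=\ord_sf(\alpha)$.
\end{proof}

\begin{pa}\label{good}
For each divisorial point $\eta\in X$ we fix such a chart, which we call the \emph{good chart} at $\eta$ and shrink freely. We regard $\theta=\theta_\eta$ as an isomorphism from the functions on this chart to the functions on its image in $X'$. It induces an isomorphism $\HH(\eta)\to\HH(h(\eta))$. For each graph $Z$ in the chart it also induces an isomorphism $\HH(\zeta_Z)\to\HH(h(\zeta_Z))$. These isomorphisms identify the valuation rings. For $h^{-1}$ we use the image charts and the maps $\theta_\eta^{-1}$.
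\end{pa}

\section{Analytic continuation}\label{s:cont}

The good charts need not cover $X$. In this section we show that the isomorphisms $\theta_\eta$ nevertheless come from a global one. We first connect them along general hypersurfaces, and then apply Corollary~\ref{nopoles}.

\begin{thm}\label{main}
Let $k$ and $k'$ be uncountable algebraically closed fields of characteristic zero. Let $X$ and $X'$ be normal Hausdorff analytic spaces over $k((t))$ and $k'((t'))$, without boundary and of pure dimension at least two. Then every homeomorphism $h\colon X\to X'$ underlies a unique analytic isomorphism.
\end{thm}

\begin{proof}
Fix $x\in X$ and affinoid neighborhoods $W$ of $x$ and $W'$ of $h(x)$. Choose a domain $N\subset\Int W\cap h^{-1}(\Int W')$ which is a neighborhood of $x$, and put $N'=h(N)$. Choose an affinoid neighborhood $W_0$ of $x$ such that $h(W_0)$ is small in $\Int N'$.

In Steps 1--3 we assume that $X'$ is smooth. By \cite{Tem}, $W'$ then has a regular model $\Y'$ on which $N'$ is the tube of an open set. Let $\Y$ be any model of $W$ as in Proposition~\ref{Gcont} on which $W_0$ is the tube of an open set.

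Replacing the ideal $\fa$ of $\Y$ by a power, choose a finite-dimensional $k$-vector space of sections of $\fa\OO_\Y$ which embeds $\Y_0$ in a projective space. Let $F\in\OO(W)$ be a general element of it, let $Z=\{F=0\}$, and let $Z_0\subset\Y_0$ be the corresponding hyperplane section. Each generic point $\xi_j$ of $Z_0$ lies in the open subset of a component of $\Y_0$ given by its good chart, and $Z$ is a graph near $\xi_j$. Let $\zeta_j$ be the unique point of $Z$ over $\xi_j$, and put $\zeta_j'=h(\zeta_j)$.

\step1{The set $h(Z)\cap N'$ is a hypersurface}
Let $V'\subset N'$ be the tube of an affine open set $V_0'\subset\Y_0'$. The ring $A'=\OO^\circ(V')$ is regular. Let $J$ be the set of $j$ such that $\zeta_j'$ lies in $V'$ and has center of dimension $n-1$. Consider the domains
\[
Q_m=h^{-1}(V')\cap\{|F|\le|t|^m\}.
\]
On a good chart at a divisorial point $\eta\in Q_m$, the reduction of $F/t^m$ and the center on $V_0'$ define a map $E\to\mathbb A^1\times V_0'$, where we identify the ground fields. The criterion of \ref{inner} shows that $\eta$ is inner unless the center of $h(\eta)$ has dimension at least $n-1$. In that case the center of $\eta$ on $\Y$ has dimension at least $n-1$ as well, by Proposition~\ref{Gcont}. For large $m$ this center lies in $Z_0$, so it is $\xi_j$ for some $j\in J$.

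As $m\to\infty$, these non-inner points can accumulate only at the $\zeta_j$ with $j\in J$. Lemma~\ref{max} and Corollary~\ref{transfer} give
\begin{equation}\label{maxhyp}
|e|\le\max_{j\in J}|e(\zeta_j')|\quad\text{on }h(Z)\cap V',\qquad e\in\OO(V').
\end{equation}
If $J$ is empty, so is $h(Z)\cap V'$, and we disregard this $V'$.

Choose $y_1,\dots,y_{n-1}\in A'$ defining a finite map to $\mathbb A^{n-1}$ from the union of the closures of the centers of the $\zeta_j'$, $j\in J$. Each $\HH(\zeta_j')$ is discretely valued, with residue field finite over $k'(y)$. So it is a finite extension of the Gauss field $H$ of $\T=k'((t'))\{y\}$. By \eqref{maxhyp} and \ref{pairs}, the image $\B$ of $\OO(V')$ in $\prod_{j\in J}\HH(\zeta_j')$ satisfies the hypothesis of Lemma~\ref{finite}.

Thus $\B$ is finite and torsion-free over $\T$. It defines a reduced hypersurface $Z'\subset V'$, which contains $h(Z)\cap V'$ by \eqref{maxhyp}. The norm on $\B$ is complete and power-multiplicative, so it is the supremum norm. Hence the $\zeta_j'$ with $j\in J$ are the Shilov points of $Z'$. They are also its only points with center of dimension $n-1$.

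Covering $V_0'$ by smaller affine open sets, we may assume that the ideal of $Z'$ in $A'$ is generated by one element $F'$. As above, the non-inner points of $V'\cap\{|F'|\le|t'|^m\}$ accumulate only at the Shilov points of $Z'$. The function $F$ vanishes at their preimages. By Lemma~\ref{max} and Corollary~\ref{transfer} it vanishes on $h^{-1}(Z')$. Therefore $Z'=h(Z)\cap V'$.

\step2{The map $h^{-1}$ is analytic on $h(Z)\cap N'$}
Let $f\in\OO(W)$. For large $m$, the function $F-t^mf$ defines the same hyperplane section $Z_0$. So Step~1 applies to it, with the same $J$ and $y$. Let $I_m\subset A'$ be the ideal of the resulting hypersurface; it is invertible. We claim that $I_m$ has a generator $F'_{m,f}$ which tends to $F'$ as $m\to\infty$.

In the good chart containing $\zeta_j'$, this hypersurface is the graph $\{\theta(F-t^mf)=0\}$. Hence the elements of $I_m$ tend uniformly to zero at the Shilov points of $Z'$. As $Z'$ is reduced, this means that $I_m\subset(F',t'^M)$, where $M\to\infty$ with $m$. In particular we have a surjection
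\[
A'/(I_m,t')\longrightarrow A'/(F',t').
\]
Both rings are Cohen--Macaulay of pure dimension $n-1$ and finite over $k'[y]$, hence torsion-free over it. The rank of the second is $\sum_{j\in J}[\HH(\zeta_j'):H]$. The first has the same rank, because the Shilov points of two graphs with the same reduction have the same value group and residue field. So the surjection is an isomorphism.

Choose $G\in I_m$ with $G\equiv F'\bmod t'$. Since $A'/I_m$ has no $t'$-torsion, $G$ generates $I_m$ by Nakayama's lemma. Write $G\equiv aF'\bmod t'^M$. Then $a\equiv1\bmod t'$, and $F'_{m,f}=G/a$ proves the claim.

The hypersurfaces $Z$ and $\{F=t^m\}$ are disjoint, so $F'_{m,1}$ is invertible on $Z'$. Set
\[
q_m=\big(F'_{m,f}/F'_{m,1}\big)\big|_{Z'}\in\OO(Z').
\]
Let $\zeta_j'$ be any of our points lying in $V'$, whether or not $j\in J$. Shrink the image of its good chart around it so that it lies in $V'$. On this chart write
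\[
F'=g\,\theta(F),\qquad F'_{m,f}=g_{m,f}\,\theta(F-t^mf).
\]
Here $g$ is invertible because $Z'$ is reduced, and $g_{m,f}\to g$ because the norm of a chart is multiplicative. At $\zeta_j'$ we therefore have
\[
q_m=\theta(f)\,g_{m,f}/g_{m,1}\longrightarrow\theta(f).
\]
This applies to all Shilov points of $Z'$. So $q_m$ converges to a function $f^\flat\in\OO(Z')$ which equals $\theta(f)$ at every $\zeta_j'\in V'$.

The map $f\mapsto f^\flat$ is then a continuous ring homomorphism, and it defines a morphism $Z'\to W$. If $f$ vanishes at a rigid point $\alpha\in h^{-1}(Z')$, then every $q_m$ vanishes at $h(\alpha)$, and so does $f^\flat$. Thus the morphism sends $h(\alpha)$ to $\alpha$. By density of rigid points its underlying map is $h^{-1}$. These morphisms agree on overlaps, as one sees at the Shilov points. We obtain a morphism $h^{-1}\colon h(Z)\cap N'\to W$ which induces $\theta$ on $\HH(\zeta_j)$ whenever $\zeta_j\in N$.

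\step3{Removal of poles}
Let $V\subset W_0$ be the tube of an affine open set $V_0\subset\Y_0$, with Shilov points $\eta_i$, and let $e\in\OO(W')$. We claim that
\begin{equation}\label{member}
\big(\theta_{\eta_i}^{-1}(e)\big)_i\in\OO(V)\subset\textstyle\prod_i\HH(\eta_i).
\end{equation}
We apply Corollary~\ref{nopoles} to the algebra generated by $\OO(V)$ and this element. Let $b$ belong to that algebra, with $\|b\|\le1$. On the good chart at each $\eta_i$, shrunk so as to lie in $V$, it is a power-bounded function.

Suppose that some $\tilde b_i$ has a polar divisor on the normalization of its component of $V_0$. That divisor has dimension $n-1\ge1$. For general $F$, the hyperplane section therefore meets it at a point where $1/\tilde b_i$ is regular. So there is a pair $(\zeta_j,\nu)$ lying in $V$ with $\nu(\tilde b)<0$.

By Step~2, functions on $V$ pull back to $Y=h(Z\cap V)$. This is a small domain in the space $h(Z)\cap\Int N'$, which has dimension $n-1$. Since $e$ also restricts to $Y$, the element $b$ gives a function $\beta\in\OO(Y)$ which equals $\theta(b)$ at all the points $\zeta_l'\in Y$. In particular $|\beta(\zeta_l')|\le1$.

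Every other divisorial point of $Y$ is sent by the morphism $h^{-1}$ to a point whose center on $V_0$ has dimension less than $n-1$. It is therefore inner for $Y$, by \ref{inner}. Lemma~\ref{max} gives $|\beta|\le1$ on $Y$. Now transport $\nu$ by $\theta$ to a valuation $\nu'$ of $\kappa(\zeta_j')$. The pair $(\zeta_j',\nu')$ lies in $Y$, because $Y$ is the preimage of $V$ under the morphism of Step~2. But $\nu'(\tilde\beta)<0$, a contradiction. This proves \eqref{member}.

\step4{Construction of the morphism}
As $V$ varies, the functions \eqref{member} glue to a function $e^\sharp\in\OO(W_0)$. It is determined by its values at the Shilov points of $W_0$, so it does not change when $\Y$ is refined. Hence $e^\sharp=\theta_\eta^{-1}(e)$ in $\HH(\eta)$ for every divisorial point $\eta\in W_0$.

It follows that $e\mapsto e^\sharp$ is a continuous ring homomorphism. The induced map $W_0\to W'$ agrees with $h$ at divisorial points, hence everywhere. These local morphisms are determined by the $\theta_\eta$, so they glue. Thus $h$ underlies a morphism when $X'$ is smooth.

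\step5{Singular points}
In general, the singular locus $S'$ of $X'$ has dimension at most $n-2$, and we have shown that $h$ is a morphism outside $h^{-1}(S')$. Let $\Y$ be any model of $W$, and let $V$, $V_0$ and $e$ be as in Step~3. On every model of $W'$, the centers of the points of $S'$ form a closed set of dimension at most $n-2$. By Proposition~\ref{Gcont} for $h^{-1}$, the centers of the points of $V\cap h^{-1}(S')$ lie in a closed set $C\subset V_0$ of dimension at most $n-2$.

The function $e$ pulls back to the tube of $V_0\setminus C$. Since $C$ has codimension at least two, the algebra of functions on this tube satisfies the hypothesis of Corollary~\ref{nopoles}. So \eqref{member} holds again, and Step~4 applies. The same construction for $h^{-1}$ gives a morphism which is inverse to this one on every $\HH(\eta)$. Hence $h$ underlies an analytic isomorphism.

\step6{Uniqueness}
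Let $\tau$ be an analytic automorphism of $X$ inducing the identity on points. Let $f$ be a power-bounded function with nonconstant reduction on a chart. For each integer $a$, the functions $f-a$ and $\tau^*f-a$ have the same zeros. So $\tau^*f-f$ vanishes on infinitely many disjoint hypersurfaces, and is zero. Every power-bounded function on the chart is a difference of two such $f$. Since functions are determined by their restrictions to charts, $\tau$ is the identity.
\end{proof}

\section{Links of singularities}\label{s:links}

We now return to non-archimedean links, using the description of their local structure given in \cite{Fan}.

\begin{thm}\label{links}
Let $R$ and $R'$ be complete normal noetherian local domains of dimension at least three, whose residue fields are uncountable, algebraically closed and of characteristic zero. Then every homeomorphism $T_R\to T_{R'}$ is induced by a unique ring isomorphism $R'\to R$. In particular, the homeomorphism group of $T_R$ is isomorphic to the group of ring automorphisms of $R$.
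\end{thm}

\begin{proof}
Choose a coefficient field $k\subset R$. For each nonzero $t\in\mathfrak m$, the open set $T_R\setminus\{t=0\}$ is the generic fiber of $\operatorname{Spf}R$ over $k[[t]]$, compatibly with the sheaves $\OO$ and $\OO^\circ$ \cite[Theorem 4.9]{Fan}. This generic fiber is a closed subspace of an open polydisc, so it has no boundary. It is normal of pure dimension $\dim R-1$, by \cite[7.1.9]{dJ} and the excellence of $R$. These open sets cover $T_R$, and the same holds for $R'$.

Theorem~\ref{main} therefore applies locally to any homeomorphism $h\colon T_R\to T_{R'}$. By uniqueness, the local analytic isomorphisms glue. Since $\OO^\circ(T_R)=R$ and $\OO^\circ(T_{R'})=R'$ by \cite[Corollary 4.14]{Fan}, we obtain a ring isomorphism which induces $h$. Conversely, every ring isomorphism induces an analytic isomorphism of the links, so uniqueness also follows from Theorem~\ref{main}.
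\end{proof}

\begin{cor}\label{mumford}
Let $x$ be a closed point of a normal complex variety of dimension $d\ge3$. Then $x$ is smooth if and only if its non-archimedean link is homeomorphic to that of the origin of $\mathbb A^d_\C$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{links} to the completed local rings.
\end{proof}

\begin{pa}
In the same way, for $R$ as in Theorem~\ref{links}, the homeomorphism type of $T_R$ determines the multiplicity and the Hilbert--Samuel function of $R$, and whether $R$ is Cohen--Macaulay, Gorenstein or rational. A homeomorphism of links also matches the essential valuations and the log essential valuations, defined by resolutions of $\Spec R$ and $\Spec R'$. For surfaces, these valuations were characterized in \cite{Fan} by means of the structure sheaf.
\end{pa}

\begin{rem}
The isomorphism in Theorem~\ref{links} cannot be required to be linear over a coefficient field, since every automorphism of $\C$ acts on the link of $\C[[x_1,\dots,x_d]]$.

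The bound on the dimension is sharp. By \cite{dF}, the links of all rational surface singularities over $\C$ are homeomorphic to the valuative tree.

The assumption on the characteristic is also necessary. In characteristic $p$, the ring $k[[x_1,\dots,x_d]]$ is a finite purely inseparable extension of its $p$-th Veronese subring, which is normal and singular for $d\ge2$. The two rings therefore have homeomorphic links. Our proof uses the uncountability of $k$ at several points, and says nothing about countable residue fields.
\end{rem}

\end{document}
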